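# Exactly $t$-wise independent permutations with optimal seed length

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $\varepsilon>0$. For all $n$ and all $t\le n^{1-\varepsilon}$, we construct a set of permutations of $n$ points that is exactly $t$-wise uniform. Its members are indexed by $O(t\log n)$ bits and can be evaluated and inverted in time $\operatorname{poly}(t,\log n)$. This answers a question of Kaplan, Naor and Reingold, which was open for every $t\ge4$. For all $t\le n$, we also construct a $t$-wise uniform set of size $n^{O(t)}$ in deterministic time $n^{O(t)}$. This makes the existence theorem of Kuperberg, Lovett and Peled for permutations constructive.

## 1. Introduction

Write $[n]=\{0,\dots,n-1\}$ and $(n)_t=n(n-1)\cdots(n-t+1)$. A *family* is a finite list of permutations of $[n]$, with repetitions allowed. It is *$t$-wise uniform* if a uniformly chosen member maps any given tuple of $t$ distinct points to any other with probability exactly $1/(n)_t$. Such a family has at least $(n)_t$ members.

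### Previous results

Cyclic, affine and Möbius groups give small examples for $t=1,2,3$ and suitable $n$. For $t\ge4$ and $n\ge25$, the only $t$-transitive groups are $A_n$ and $S_n$. To our knowledge, the best results for $t\ge 4$ were the following.

- Kaplan, Naor and Reingold [KNR] posed the problem of constructing exact families. They constructed efficiently computable *$\delta$-approximate* families with seed length $O(t\log n+\log(1/\delta))$. See also Kassabov [Ka].
- Alon and Lovett [AL] showed that a sufficiently good approximate family supports an exact *non-uniform* distribution, whose weights can be found in time $n^{O(t)}$. Du, Cheng and Ma [DCM] recently gave a similar reweighting for unitary designs, also without an efficient sampler.
- Kuperberg, Lovett and Peled [KLP] proved that $t$-wise uniform sets of size $(cn)^{ct}$ *exist*. They asked for an algorithmic version of their results.
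- The smallest *explicit* sets, due to Finucane, Peled and Yaari [FPY], have size at most $t^{2n}$, for $n=2^a$ and $t=2^b-1$.
- Harvey and Sahami solved the algorithmic problem for orthogonal arrays [HS1]. They also constructed families of size $n^{O(t)}$ with the weaker property that the relative order of any $t$ images is uniform [HS2].

### New results

**Theorem 1.** Fix $0<\varepsilon<1$. For all $n\ge2$ and $1\le t\le n^{1-\varepsilon}$, there is a $t$-wise uniform set of $N\le n^{C_\varepsilon t}$ distinct permutations $\pi_0,\dots,\pi_{N-1}$ of $[n]$ with the following property. A deterministic algorithm computes $N$ from $(n,t)$, and computes $\pi_i(x)$ and $\pi_i^{-1}(x)$ from $(n,t,i,x)$, in time $\operatorname{poly}(t,\log n)$.

**Theorem 2.** For all $n\ge 2$ and $1\le t\le n$, a deterministic algorithm lists a $t$-wise uniform set of $n^{O(t)}$ distinct permutations of $[n]$ in time $n^{O(t)}$. The implied constants are absolute.

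In both theorems the logarithm of the size is optimal up to a constant factor. The seed in Theorem 1 is a uniform element of $[N]$. A fixed number of fair bits cannot work in general, because $(n)_t$ must divide $N$.

We do not optimize the constants. For $t=n^{1-o(1)}$ we obtain optimal seed length from Theorem 2, but we do not claim evaluation in time $\operatorname{poly}(t,\log n)$.

### Method

Our starting point is the integral Schur–Weyl duality of Bowman, Doty and Martin [BDM]. They show that every locally consistent array of $t$-wise marginals lifts to the group ring of $S_n$, over any commutative ring. Their proof passes between $S_n$ and a smaller symmetric group through invariants that fix a point.

We apply this lifting idea to the *error* of an approximate family. Control of denominators is what lets us correct the error while keeping a short, uniform seed. The lift in [BDM] comes from a double induction, whereas we need a closed formula. We prove one in Section 3 by setting aside $O(t)$ fixed points.

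Section 4 uses the formula to cancel the error exactly. The error itself is never computed. It suffices to write it as an average of tiny terms, each of which is computable. Sections 5 and 6 construct an approximate family whose error has this form, using a high-radix Thorp shuffle [Th]. Section 7 proves the theorems.

We use two standard algorithmic facts. The field $\mathbb F_{2^f}$ can be constructed deterministically in time $\operatorname{poly}(f)$ [Sh]. The roots in that field of a polynomial of degree $D$ can be found deterministically in time $\operatorname{poly}(f,D)$ [Be].

## 2. Notation and expansions

Permutations compose from right to left. We regard signed measures on $S_n$ as elements of $\mathbb QS_n$, and identify a family with the law of a uniformly chosen member. Let $u_Y$ be the uniform measure on $\operatorname{Sym}(Y)$.

Write $\alpha\equiv\alpha'$ if the two elements act identically on the vector space spanned by injective $t$-tuples. This relation is preserved by multiplication on either side, and it implies equality of total masses. A family $\mu$ is $t$-wise uniform exactly when $\mu\equiv u_{[n]}$.

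Throughout, $k=2t$, $m>k$ and $A=[m]$. Let $X$ be the set of injective $k$-tuples from $A$. For $\alpha\in\mathbb Q\operatorname{Sym}(A)$, let $P(\alpha)$ be its matrix on $\mathbb Q^X$, so that $P(g)e_x=e_{gx}$. Put $U=P(u_A)$.

**Definition.** An *expansion* of a matrix $E$ on $\mathbb Q^X$ is a formula
$$
Ee_x=\frac1W\sum_{\omega\in[W]}w(x,\omega)\,e_{y(x,\omega)}\qquad(x\in X),
$$
where every $w(x,\omega)$ lies in $Q^{-1}\mathbb Z$ for a specified positive integer $Q$. Its *weight* is $\max|w|$ and its *size* is $WQ$. It is *efficient* if its size is $m^{O(k)}$ and $W,Q,w,y$ are computable in time $\operatorname{poly}(k,\log m)$.

We use three immediate rules.

1. A sum of $W$ terms $a_\omega e_{y_\omega}$ is an average of weight $W\max|a_\omega|$.
2. Expansions of $E_1,E_2$ give an expansion of $E_1E_2$. The weights and the sizes multiply.
3. They also give an expansion of $E_1+E_2$, indexed by $\{1,2\}\times[W_1]\times[W_2]$. Its weight is at most twice the larger weight.

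Our index sets are products of intervals, sets of injective tuples, and sets of subsets of bounded size. We identify them with intervals by the usual polynomial-time ranking algorithms.

## 3. An explicit lift

Let $n=m+r$ with $r\ge k$, and let $R=[n]\setminus A=\{a_1,\dots,a_r\}$. For $g\in\operatorname{Sym}(A)$ and $S=\{x_1<\dots<x_j\}\subseteq A$ with $j\le k$, define
$$
h(g|_S)=\prod_{i=1}^j\bigl(g(x_i)\ \ a_i\bigr)\ \prod_{i=1}^j(x_i\ \ a_i),
\qquad
c_j=(-1)^{k-j}\binom{m-j-1}{k-j}.
$$
The permutation $h(g|_S)$ depends only on the restriction of $g$ to $S$.

**Lemma 3.** For every $g\in\operatorname{Sym}(A)$,
$$
u_Rg\equiv\sum_{S\subseteq A,\ |S|\le k}c_{|S|}\;u_R\,h(g|_S)\,u_R. \tag{1}
$$

*Proof.* Every polynomial $F$ of degree at most $k$ on $\{0,1\}^A$ satisfies
$$
F(1_A)=\sum_{|S|\le k}c_{|S|}F(1_S). \tag{2}
$$
Indeed, in the multilinear form of $F$, the coefficient of $\prod_{x\in T}z_x$ is $\sum_{S\subseteq T}(-1)^{|T\setminus S|}F(1_S)$. Sum this over $|T|\le k$ and use $\sum_{i=0}^{k-j}(-1)^i\binom{m-j}{i}=c_j$.

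The permutation $h=h(g|_S)$ agrees with $g$ on $S$, maps $gS\setminus S$ into $R$, and fixes the rest of $A$. Moreover, $h(R)\cap A=S\setminus gS$. With $z=1_S$, the size of this last set is
$$
D(z)=\sum_{x\in A}z_x(1-z_{g^{-1}x}).
$$

Fix injective $t$-tuples $v,w$ from $[n]$. For $Y,Y'\in\{A,R\}$, let $n_{YY'}$ count the indices $i$ with $v_i\in Y$ and $w_i\in Y'$. For independent uniform $\rho,\rho'\in\operatorname{Sym}(R)$, the probability that $\rho h\rho'v=w$ is
$$
F(z)=\frac{(r-D(z))_{n_{RR}}}{(r)_{n_{RA}+n_{RR}}\,(r)_{n_{AR}+n_{RR}}}\ \prod_{i=1}^t f_i(z),
$$
where
$$
f_i(z)=\begin{cases}
z_{v_i}\mathbf 1[w_i=gv_i]+(1-z_{v_i})(1-z_{g^{-1}v_i})\mathbf 1[w_i=v_i]&v_i,w_i\in A,\\
(1-z_{v_i})z_{g^{-1}v_i}&v_i\in A,\ w_i\in R,\\
z_{w_i}(1-z_{g^{-1}w_i})&v_i\in R,\ w_i\in A,\\
1&v_i,w_i\in R.
\end{cases}
$$
To see this, note that $\rho'$ must send each point of type $RA$ to $h^{-1}(w_i)$. It must send the points of type $RR$ into the $r-D(z)$ points of $R$ that $h$ keeps in $R$. Then $\rho$ must take prescribed values at $n_{AR}+n_{RR}$ points.

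The polynomial $F$ has degree at most $2t=k$. At $z=1_A$ it vanishes unless $n_{AR}=n_{RA}=0$ and $w_i=gv_i$ for all $v_i\in A$. In that case it equals $1/(r)_{n_{RR}}$. So $F(1_A)$ is the corresponding matrix entry of $u_Rg$, and (2) gives (1). ∎

## 4. Cancelling the error exactly

**Proposition 4.** Let $n=m+r$ with $r\ge k$. Let $\mu$ be a family of size $N$ on $A$. Suppose $P(\mu)-U$ has an expansion of size $WQ$ and weight at most $n^{-16r}$. Then there is a $t$-wise uniform family on $[n]$ of size at most $NWQ\,n^{28r}$.

Each member has the form $gb$, where $g$ is a member of $\mu$ named by the seed and $b$ is a product of $O(r)$ transpositions. These transpositions are computable from the seed in time $\operatorname{poly}(r,\log(nNWQ))$, using one term of the expansion and $O(r)$ evaluations of $g^{\pm1}$.

*Proof.* **A base distribution.** Let
$$
\mathcal C=\{(m\ \ j_m)(m+1\ \ j_{m+1})\cdots(n-1\ \ j_{n-1}):0\le j_i\le i\},
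$$
where $(i\ \ i)$ is the identity. Every $\sigma\in S_n$ factors uniquely as $\sigma'\gamma$ with $\sigma'\in\operatorname{Sym}(A)$ and $\gamma\in\mathcal C$. To find $\gamma$, set $j_{n-1}=\sigma^{-1}(n-1)$, remove that transposition, and continue. This takes $r$ evaluations of $\sigma^{-1}$.

Let $\Lambda=\operatorname{Sym}(R)\times\mathcal C\times([n]^2)^{5r}$, so $|\Lambda|\le n^{12r}$. For $\lambda\in\Lambda$, let $b(\lambda)$ be the product of its components in order, reading each pair as a transposition. Let $\nu$ be the law of $b(\lambda)$ for uniform $\lambda$. Since $u_R$ commutes with $\operatorname{Sym}(A)$,
$$
u_R\nu=\nu,\qquad u_A\nu=u_{[n]}. \tag{3}
$$
Given a product of at most $5r$ transpositions, we can write down a $\lambda$ representing it. Fix $\lambda_0$ with $b(\lambda_0)=1$.

**Moving the error next to a given permutation.** Put $\alpha=\mu-u_A$. By (3), $\mu\nu-u_{[n]}=\alpha\nu=u_R\alpha\nu$.

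For $S\subseteq A$ with $|S|\le k$, let $x^S\in X$ list $S$ in increasing order, followed by the smallest unused points. Let $h_{S,\omega}$ be the permutation $h$ associated with the restriction to $S$ of the map $x^S\mapsto y(x^S,\omega)$. The $S$-term of (1) depends on $g$ only through $gx^S$. By linearity,
$$
u_R\alpha\equiv\frac1W\sum_{S,\omega}c_{|S|}\,w(x^S,\omega)\,u_Rh_{S,\omega}u_R.
$$
Hence, for every $g\in\operatorname{Sym}(A)$,
$$
g^{-1}\alpha\nu\equiv\frac1{W|\Lambda|}\sum_{S,\omega,\lambda'}c_{|S|}\,w(x^S,\omega)\,u_R\,g^{-1}h_{S,\omega}b(\lambda').
$$

Factor $g^{-1}h_{S,\omega}b(\lambda')=\sigma'\gamma$ as above, and apply (1) to $u_R\sigma'$. The permutations that result have the form
$$
\rho\,h(\sigma'|_T)\,\rho'\gamma,\qquad \rho,\rho'\in\operatorname{Sym}(R),\quad |T|\le k.
$$
Each is a product of at most $r+2k+r+r\le5r$ transpositions. Write it as $b(\lambda_{g,i})$, where $i=(S,T,\omega,\lambda',\rho,\rho')$.

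Let $I$ be the set of all these indices $i$. Let $Z\le n^k$ be the number of subsets of $A$ of size at most $k$. We have shown that
$$
g^{-1}\alpha\nu\equiv\mathbb E_{i\in I}\bigl[\xi_i\,b(\lambda_{g,i})\bigr],
\qquad \xi_i=Z^2c_{|S|}c_{|T|}\,w(x^S,\omega)\in Q^{-1}\mathbb Z. \tag{4}
$$
The left side has total mass zero, so $\mathbb E_i\xi_i=0$. Since $|c_j|\le n^k$, we also have
$$
|\Lambda|\,|\xi_i|\le n^{12r}n^{4k}n^{-16r}\le1.
$$

**The sampler.** Choose a member $g$ of $\mu$, and elements $\lambda\in\Lambda$, $i\in I$ and $v\in[Q]$, uniformly and independently. If $v<Q|\Lambda||\xi_i|$, make the following change:

- if $\xi_i>0$ and $\lambda=\lambda_{g,i}$, replace $\lambda$ by $\lambda_0$;
- if $\xi_i<0$ and $\lambda=\lambda_0$, replace $\lambda$ by $\lambda_{g,i}$.

Output $g\,b(\lambda)$.

Given $g$ and $i$, the replacement has probability exactly $|\xi_i|$. By (4), the conditional law of $b(\lambda)$ given $g$ is therefore
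$$
\nu-\mathbb E_i\bigl[\xi_i(b(\lambda_{g,i})-1)\bigr]\equiv\nu-g^{-1}\alpha\nu.
$$
Multiply on the left by $g$ and average. The output law is $\equiv\mu\nu-\alpha\nu=u_{[n]}$.

The number of seeds is $N|\Lambda||I|Q\le NWQ\,n^{28r}$. Computing $\xi_i$ and $\lambda_{g,i}$ takes one term of the expansion, the factor $\gamma$, and the values of $\sigma'$ on $T$. ∎

## 5. The error of a shuffle

Fix $\varepsilon$, and fix a power of two $q$ with $q^{\varepsilon/100}\ge6^4$. Constants may now depend on $\varepsilon$. In Sections 5 and 6, assume that $m$ is a sufficiently large multiple of $q$ and that $k=2t\le4m^{1-\varepsilon}$. Put
$$
s=\lfloor t/4\rfloor,\qquad \ell=\lfloor\log_qm\rfloor\ge2,\qquad L=4\ell.
$$

### The shuffle

One *round* consists of $m/q$ *switches* $\sigma_z\in S_q$, for $z\in[m/q]$. It acts on $A$ by
$$
a\frac mq+z\ \longmapsto\ qz+\sigma_z(a)\qquad(a\in[q]).
$$
We say that this point uses *port* $a$ of switch $z$. Thus a point $x$ moves to $qx+d \bmod m$, where $d=\sigma_z(a)$ is its *digit*.

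Each switch is set by a constant number $\beta$ of bits. These encode a number in $[2^{\lceil\log_2q!\rceil}]$, whose residue modulo $q!$ selects a permutation, and a cyclic shift to apply afterwards. With uniform bits, each $\sigma_z(a)$ is uniform and each permutation has probability at most $2/q!$. So prescribing the outputs at $j\ge1$ distinct ports has probability at most
$$
2/(q)_j\le2(e/q)^j\le(6/q)^j. \tag{5}
$$

In this section all bits are independent and uniform. Let $M$ be the transition matrix of $L$ rounds on $X$.

Let $\mathcal N\subseteq\mathbb Q^X$ be spanned by the indicator vectors of the sets $\{y\in X:y_J=z\}$, where $J$ is a set of at most $s$ coordinates. This subspace is invariant under $\operatorname{Sym}(A)$.

**Lemma 5.** There is a matrix $\Delta$ with an efficient expansion of weight at most $m^{-\varepsilon k/50}$ such that every column of $M-\Delta$ lies in $\mathcal N$.

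*Proof.* Fix $x\in X$ and regard its coordinates as particles. A *history* is an array of digits $d\in[q]^{k\times L}$. It defines positions
$$
x_{i,0}=x_i,\qquad x_{i,j}=qx_{i,j-1}+d_{i,j}\bmod m.
$$
Its probability $p(d)$ is a product over the visited switches. It is computable in polynomial time and is a multiple of $2^{-\beta kL}$. If $p(d)>0$, the particles always occupy distinct positions, so (5) gives
$$
p(d)\le(6/q)^{kL}. \tag{6}
$$

**Step 1: decompose each particle.** Let $K$ be the one-round transition matrix for one particle, and let $\mathbf u\in\mathbb Q^A$ be the uniform probability vector. Then
$$
K^je_z=q^{-j}\sum_{a\in[q^j]}e_{q^jz+a\bmod m}. \tag{7}
$$
Each entry of $K^j$ is easily computed and is within $q^{-j}$ of $1/m$. Telescoping gives
$$
e_{x_{i,L}}=\mathbf u+\bigl(K^{3\ell}e_{x_{i,\ell}}-\mathbf u\bigr)
+\sum_{j=\ell+1}^{L}K^{L-j}\bigl(e_{x_{i,j}}-Ke_{x_{i,j-1}}\bigr). \tag{8}
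$$
Call these summands the *uniform term*, the *residual term*, and the *increments*.

By (7), each summand is an explicit average of weighted basis vectors over the index set $\{\pm\}\times[q^L]\times[m]$. For the uniform term the coefficients are $1$, and for an increment they are $\pm2$. For the residual term they are $mK^{3\ell}(y,x_{i,\ell})-1$, for $y\in[m]$. These have absolute value at most $mq^{-3\ell}\le1/m$.

A *type* $\tau$ selects one summand of (8) for each particle. There are at most $L^k$ types. Let $V_\tau(d)$ be the tensor product of the selected summands. Let $\Pi:\mathbb Q^{A^k}\to\mathbb Q^X$ delete the non-injective tuples. Then
$$
Me_x=\sum_\tau\Pi\,\mathbb E\,V_\tau.
$$
If $\tau$ selects at most $s$ non-uniform terms, then $\Pi V_\tau(d)\in\mathcal N$ for every $d$. Define $\Delta e_x$ to be the sum over all the other types.

Put $\kappa=\lfloor s/3\rfloor+1$, so that $\kappa>k/24$ and $s\ge3\kappa-3$. Each remaining type selects at least $\kappa$ residual terms or at least $2\kappa-1$ increments.

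In the first case, sum over all $q^{kL}$ histories. By (6), this expresses $\mathbb EV_\tau$ as an average of weight at most
$$
2^k\,6^{kL}\,m^{-\kappa}. \tag{9}
$$
Steps 2 and 3 treat the types not covered by this case.

**Step 2: isolated increments cancel.** Suppose particle $i$ selects the increment at round $j_i$. Let $F_i$ be the event that no other particle uses its switch in that round. This event is determined before round $j_i$. Let $G$ be the event that none of the events $F_i$ occurs. We claim that
$$
\mathbb EV_\tau=\mathbb E[\mathbf 1_GV_\tau]. \tag{10}
$$

Order the particles that select increments by $(j_i,i)$. Partition the complement of $G$ according to the first $i$ for which $F_i$ occurs. The part indexed by $i$ is determined before round $j_i$.

On this part, condition on the earlier rounds, and then on every remaining switch except the one used by $i$ in round $j_i$. No other particle uses that switch. So all the other trajectories are determined, and hence so are all the other factors of $V_\tau$. The digit $d_{i,j_i}$ is still uniform, so the factor belonging to $i$ has mean zero. This proves (10).

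**Step 3: the histories in $G$ have short codes.** For a history in $G$, join two particles if they use the same switch in some round $j>\ell$. This graph has at least $2\kappa-1$ non-isolated vertices. Two-colour a spanning forest on those vertices, and take a set $D$ of $\kappa$ vertices of one colour. Every $i\in D$ has a neighbour outside $D$. Make all choices by a fixed polynomial-time rule.

Encode the history by recording:

- the set $D$;
- for each $i\in D$, a neighbour outside $D$, a round $j>\ell$ in which they share a switch, and the port used by $i$ in that round;
- all digits except $d_{i,j-\ell},\dots,d_{i,j-1}$ for these pairs $(i,j)$.

The code determines all trajectories outside $D$. Hence it determines $x_{i,j-1}$ for each recorded pair $(i,j)$. The retained digits determine $x_{i,j-\ell-1}$. The omitted digits, read as a number in base $q$, are congruent to
$$
x_{i,j-1}-q^\ell x_{i,j-\ell-1}\pmod m.
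$$
Since $q^\ell\le m$, this recovers them.

The codes lie in a product set of size at most $2^k(kLq)^\kappa q^{kL-\kappa\ell}$. We sum over this set instead of over $G$. An element contributes zero unless it decodes to a history in $G$ and is the code of that history. This can be tested in polynomial time.

By (6), (10) and $q^\ell>m/q$, we have expressed $\mathbb EV_\tau$ as an average of weight at most
$$
4^k\,6^{kL}\,(kLq^2/m)^\kappa.
$$
This bound also dominates (9).

**Step 4: sum over types.** Use the product of the index sets from the two cases as a common index set, and add the type as a further index. Apply $\Pi$ by giving non-injective tuples coefficient zero. The index set has size $m^{O(k)}$, and $2^{\beta kL}q^{3\ell k}=m^{O(k)}$ is a common denominator. So the expansion of $\Delta$ is efficient.

Since $6^L\le m^{\varepsilon/100}$, its weight for large $m$ is at most
$$
(4L\,6^L)^k(kLq^2/m)^\kappa
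\le(4Lm^{\varepsilon/100})^k(4Lq^2m^{-\varepsilon})^{k/24}
\le m^{-\varepsilon k/50}.\qquad∎
$$

## 6. A short seed for the shuffle

**Proposition 6.** Fix a constant $C$. Under the assumptions of Section 5, there is a family $\psi$ on $A$ of size $m^{O(k)}$ with the following properties.

1. Its members and their inverses can be evaluated from their seeds in time $\operatorname{poly}(k,\log m)$.
2. If $\varphi$ is an $s$-wise uniform family on $A$ of size $N'$, then $P(\varphi\psi)-U$ has an expansion of weight at most $m^{-Ck}$ and size at most $N'm^{O(k)}$. Each term is computable in polynomial time, using the values of one member of $\varphi$ at $k$ points.

*Proof.* Take $T=BL$ rounds, where $B$ is a large constant. With independent bits the transition matrix is $M^B$. Since $M\mathcal N\subseteq\mathcal N$, induction shows that the columns of $M^B-\Delta^B$ lie in $\mathcal N$. Choose $B$ so that the efficient expansion of $\Delta^B$ has weight at most $m^{-Ck}/4$.

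We generate the bits by a version of the small-bias constructions of [NN, AGHP]. Label them by distinct elements $\iota\in\mathbb F_{2^v}$, where $v=O(\log m)$. Put $H=\beta kT=O(k\log m)$.

Let $F_\iota$ be the polynomial over $\mathbb F_2$, of degree less than $vH$, whose coefficient list is the concatenation of the binary coordinates of $1,\iota,\dots,\iota^{H-1}$. By the Vandermonde determinant, any set of at most $H$ of these polynomials is linearly independent over $\mathbb F_2$.

A seed for $\psi$ is a pair $(\theta,\theta')\in\mathbb F_{2^f}^2$, with $f$ chosen below. Bit $\iota$ is the binary dot product $\langle F_\iota(\theta),\theta'\rangle$.

We expand $\Gamma=P(\psi)-M^B$. Fix $x\in X$ and a history $d\in[q]^{k\times T}$. Let $y(d)$ be its endpoint and $p(d)$ its probability under independent bits. Whether $d$ occurs depends only on the set $J(d)$ of bits in the switches it visits, and $|J(d)|\le H$.

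Call $\theta$ *bad for $d$* if the elements $F_\iota(\theta)$, for $\iota\in J(d)$, are linearly dependent over $\mathbb F_2$. If $\theta$ is not bad, these bits are independent and uniform as $\theta'$ varies. Therefore
$$
\Gamma e_x=2^{-2f}\sum_d\ \sum_{\theta\text{ bad for }d}\ \sum_{\theta'}
\bigl(\mathbf 1[(\theta,\theta')\text{ produces }d]-p(d)\bigr)e_{y(d)}.
$$
Histories with a non-injective endpoint have coefficient zero.

For a bad $\theta$, Gaussian elimination finds a canonical nonempty $J'\subseteq J(d)$ with $\sum_{\iota\in J'}F_\iota(\theta)=0$. Encode $\theta$ by $J'$ and by its rank among the roots of the nonzero polynomial $\sum_{\iota\in J'}F_\iota$. There are at most $2^HvH$ codes. Root finding lets us decode, and test the validity of a code, in polynomial time.

Summing over codes as in Step 3 above gives an expansion of $\Gamma$ of weight at most
$$
q^{kT}\,2^H\,vH\,2^{-f}.
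$$
A choice $f=O(k\log m)$ makes this at most $m^{-Ck}/4$. The expansion is then efficient, and property 1 holds.

Finally, $P(\varphi)-U$ annihilates $\mathcal N$. Indeed, a permutation $g$ maps $\{y:y_J=z\}$ to $\{y:y_J=gz\}$, and $\varphi$ is $s$-wise uniform. Since $UP(\psi)=U$,
$$
P(\varphi\psi)-U=(P(\varphi)-U)(M^B+\Gamma)=(P(\varphi)-U)(\Delta^B+\Gamma).
$$
The first factor has an expansion of weight $2$ and size $2N'|X|$, indexed by a sign, a member of $\varphi$ and an element of $X$. The rules of Section 2 now give property 2. ∎

## 7. Proofs of the theorems

To remove repetitions we use the following observation. Let $\tau_0,\dots,\tau_{p-1}$ be disjoint transpositions, and write $\tau^z=\prod_j\tau_j^{z_j}$ for $z\in\mathbb F_2^p$. Let $\mathcal D\subseteq\mathbb F_2^p$ be the row space of a matrix in which any $t$ columns are linearly independent. Any $t$ coordinates are uniform on each coset of $\mathcal D$, and the images of $t$ points under $\tau^z$ depend on at most $t$ coordinates. Hence, for every $z_0$,
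$$
\mathbb E_{z\in z_0+\mathcal D}\,\tau^z\equiv\mathbb E_{z\in\mathbb F_2^p}\,\tau^z. \tag{11}
$$

### Proof of Theorem 1

If $n$ is bounded in terms of $\varepsilon$, use $S_n$. So assume $n$ is large.

**Construction.** Put $n_0=n$ and $t_0=t$. While $t_i\ge1$, let $t_{i+1}=\lfloor t_i/4\rfloor$, and let $n_{i+1}$ be the largest multiple of $q$ not exceeding $n_i-2t_i$. Then $r_i=n_i-n_{i+1}$ satisfies
$$
2t_i\le r_i\le(q+2)t_i.
$$
The sum of the $r_i$ is $O(n^{1-\varepsilon})$, so every $n_i\ge n/2$. Thus the assumptions of Section 5 hold for $m=n_{i+1}$ and $k=2t_i$.

We construct a $t_i$-wise uniform family $\varphi_i$ on $[n_i]$ by downward induction on $i$. When $t_i=0$, take the identity alone.

Otherwise, apply Proposition 6 with $\varphi=\varphi_{i+1}$ and $C=16(q+2)$. Since $n_i\le m^2$, the resulting weight is at most $m^{-Ck}\le n_i^{-16r_i}$. Apply Proposition 4 to $\mu=\varphi_{i+1}\psi$ to obtain $\varphi_i$.

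**Size.** Let $N_i$ be the size of $\varphi_i$. The family $\mu$ and its error expansion each contribute one factor $N_{i+1}$. So $N_i\le N_{i+1}^2n^{C't_i}$ for a constant $C'$, and
$$
\log N_0\le C'\log n\sum_{i\ge0}2^i\frac t{4^i}=2C't\log n.
$$

**Time.** Describe a member of $\varphi_i$ as a product of transpositions and shuffles, with each shuffle given by its seed. This description has $O(t_i\log n)$ bits and permits evaluation and inversion in polynomial time.

To compute the description from the seed, we need the descriptions of two members of $\varphi_{i+1}$. One is part of $g$ in Proposition 4. The other is used in the single required term of the expansion. The remaining work is polynomial. The recursion is binary and has depth at most $1+\log_4t$, so the total time is $\operatorname{poly}(t,\log n)$.

**Distinctness.** Let $g_0,\dots,g_{N_0-1}$ be the members of $\varphi_0$. Put $v=\lceil\log_2n\rceil$ and $p=tv+\lceil\log_2N_0\rceil$. Since $p=O(t\log n)$, we have $2p\le n$. Take $\tau_j=(2j\ \ 2j+1)$ for $j\in[p]$.

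Let $\mathcal D$ be the row space of the binary matrix with columns $(1,\iota,\dots,\iota^{t-1})$, for $p$ distinct elements $\iota\in\mathbb F_{2^v}$. Its dimension is at most $tv$. Linear algebra therefore gives efficiently computable representatives $z_a$, for $a\in[N_0]$, of distinct cosets of $\mathcal D$.

For a permutation $\pi$, define $o(\pi)\in\mathbb F_2^p$ by $o(\pi)_j=\mathbf 1[\pi(2j)>\pi(2j+1)]$. Then $o(\pi\tau^z)=o(\pi)+z$. Our final family is
$$
\pi_{a,c}=g_a\,\tau^{\,o(g_a)+z_a+c}\qquad(a\in[N_0],\ c\in\mathcal D).
$$
By (11), applied separately for each $a$, it is $t$-wise uniform. Its members are distinct, because $o(\pi_{a,c})=z_a+c$ determines $(a,c)$. Its size is $n^{O(t)}$, and evaluation and inversion remain polynomial. ∎

### Proof of Theorem 2

Let $\delta_0>0$ be a small absolute constant. If $t>\delta_0n$, list $S_n$. Otherwise put $r=k=2t$, $m=n-r$ and $N'=n^{35k}$.

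**A family with repetitions.** We choose $g_1,\dots,g_{N'}\in\operatorname{Sym}(A)$ successively. Write $E_i=\sum_{j\le i}(P(g_j)-U)$. Choose $g_i$ so that, in the Frobenius inner product,
$$
\langle E_{i-1},P(g_i)-U\rangle\le0.
$$
This quantity has mean zero for uniform $g_i$. So the method of conditional expectations finds a suitable $g_i$, fixing one value at a time. Each conditional expectation takes time $n^{O(k)}$, because the conditional mean of an entry of $P(g_i)$ is zero or the reciprocal of a falling factorial.

Since $\|P(g)-U\|_F^2\le n^k$, we get $\|E_{N'}\|_F^2\le N'n^k$. Expand each column of $E_{N'}/N'$ over all $y\in X$. This expansion has $W=|X|$ and $Q=N'$, and its weight is at most
$$
n^{3k/2}(N')^{-1/2}=n^{-16r}.
$$
Proposition 4 gives a $t$-wise uniform family of size $N=n^{O(t)}$, which can be listed in time $n^{O(t)}$.

**Removing repetitions.** Let $d=\lfloor\log_2n\rfloor$ and $p=2^{d-1}>n/4$. Choose $p$ binary columns greedily, each different from every sum of fewer than $t$ earlier columns. This Gilbert–Varshamov construction gives, in time $n^{O(t)}$, a space $\mathcal D\subseteq\mathbb F_2^p$ as in (11). For small enough $\delta_0$,
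$$
|\mathcal D|\le2\sum_{i<t}\binom pi\le\min\{2n^t,\,2^{p/4}\}.
$$

Let $J$ be the least integer with $2^{pJ/2}>N$. If $J>d$, then $N\ge2^{pd/2}\ge n^{n/16}$. In that case $n!\le N^{16}$, and we list $S_n$.

Suppose $J\le d$. For $1\le j\le J$, let $H_j\cong\mathbb F_2^p$ be generated by the $p$ transpositions of $[2^d]$ that change only the $j$th binary digit. The product map $H_1\times\dots\times H_J\to S_n$ is injective. Indeed, the factor applied first is the only one that changes digit $J$, so it can be recovered and removed.

A *box* is the product of one coset of $\mathcal D$ from each $H_j$. The boxes are pairwise disjoint, and each has $|\mathcal D|^J$ elements. By (11), their uniform measures are all equivalent under $\equiv$. The number of boxes is
$$
(2^p/|\mathcal D|)^J\ge2^{pJ/2}|\mathcal D|^J>N|\mathcal D|^J.
$$

Process the $N$ members $\pi$ of our family in turn. For each one, choose a box $\mathcal B$ such that $\pi\mathcal B$ avoids everything already output, and output $\pi\mathcal B$. Fewer than $N|\mathcal D|^J$ boxes are excluded, so a suitable box is found within that many trials.

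The resulting set is $t$-wise uniform, because its law is equivalent to $u_{[n]}$ times a fixed probability measure. By the minimality of $J$, its size is
$$
N|\mathcal D|^J\le N|\mathcal D|\,2^{p(J-1)/4}\le N^{3/2}|\mathcal D|=n^{O(t)}.
$$
The running time is polynomial in this bound. ∎
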